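\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\rsc}{{\rm sc}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\pr}[1]{\langle #1\rangle}

\begin{document}
\title{Intrinsic mirrors of character varieties and Langlands duality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{abstract}
Let $S$ be a surface with $n$ punctures, and $G$ a simple complex algebraic group. The $G$-local systems on $S$ with fixed generic monodromy classes at the punctures form an affine log Calabi--Yau variety. Its intrinsic mirror is the spectrum of an algebra determined by counts of rational curves.

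We calculate this mirror for every $G$, every genus, and $n\geq 2$. After a base change, it is the family of relative character varieties of the Langlands dual group. This proves a conjecture of Bousseau and Chattopadhyay in these cases, with the mirror defined by the curve counts of Keel and Yu. The conjecture was known in rank one, for two surfaces.
\end{abstract}

\section{Introduction}

\subsection{Summary}

Let $S$ be a closed oriented surface $\overline S$ of genus $g$ with $n$ points removed. Throughout the paper we assume that
\begin{equation}\label{adm}
n\geq 2,\qquad 2g-2+n>0.
\end{equation}
Let $G$ be a connected complex algebraic group with simple Lie algebra. Write $G=G_\rsc/Z$, where $G_\rsc$ is simply connected and $Z$ lies in its center $Z_\rsc$. Let $H$ be the Cartan group of $G_\rsc$, and $W$ the Weyl group. The same objects for the Langlands dual group $G^\vee$ carry the superscript $\vee$.

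Let ${\rm Loc}_G={\rm Hom}(\pi_1S,G)/\!/G$. The monodromies at the punctures give a map ${\rm Loc}_{G_\rsc}\to (H/W)^n$. We set
\[
\cM_\rsc:={\rm Loc}_{G_\rsc}\times_{(H/W)^n}H^n,\qquad \cM_G:=\cM_\rsc/H^1(\overline S,Z).
\]
So $\cM_G$ is a family over $H^n$. A point $h\in H^n$ is \emph{generic} if its coordinates are algebraically independent over $\Q$. The fiber $U_{G,h}$ over such a point is the relative character variety of $G$ if $G$ is simply connected. Otherwise the relative character variety is disconnected, and its components are the varieties $U_{G,h}$ for the various lifts $h$ of the monodromy classes.

The variety $U_{G,h}$ is affine and log Calabi--Yau. Its \emph{mirror algebra} is an algebra over a Laurent ring $\C[t_i^{\pm1}]$ which encodes the rational curves in $U_{G,h}$, see Definition \ref{defmirror}.

\begin{theorem}\label{main}
Assume \eqref{adm}, and let $h$ be generic. Then the mirror algebra $\mathcal R$ of $U_{G,h}$ exists. Set ${\bf T}={\rm Spec}\,\C[t_i^{\pm1/|Z_\rsc|}]$. There are a flat surjective map of tori ${\bf T}\to (H^\vee)^n$ and an isomorphism over ${\bf T}$
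\[
{\rm Spec}\bigl(\mathcal R\otimes_{\C[t_i^{\pm1}]}\mathcal O({\bf T})\bigr)\ \cong\ \cM_{G^\vee}\times_{(H^\vee)^n}{\bf T}.
\]
\end{theorem}

When $G={\rm SL}_m$ the variety $U_{G,h}$ is smooth. Keel and Yu \cite{KY} assign a mirror family to each of its simple normal crossing compactifications.

\begin{corollary}\label{cor}
Assume \eqref{adm}. After a base change, the Keel--Yu mirror family of the generic relative ${\rm SL}_m$-character variety of $S$ is a surjective pull back of the family $\cM_{{\rm PGL}_m}$. The same holds for any pair $(G,G^\vee)$ such that $U_{G,h}$ is smooth.
\end{corollary}

We prove Theorem \ref{main} and Corollary \ref{cor} in Section \ref{secproof}. The Keel--Yu construction is compared with that of Gross and Siebert \cite{GSi} in \cite{J}.

\paragraph{The conjecture.}
Hitchin systems of Langlands dual groups are dual torus fibrations \cite{HT,DP}. Bousseau and Chattopadhyay \cite[Section 1.2]{BC} conjectured a Betti counterpart: after a base change, the intrinsic mirror of a general relative $G$-character variety is the family of relative $G^\vee$-character varieties. They proved it for ${\rm PGL}_2$ on the once-punctured torus. The case of ${\rm PGL}_2$ on the four-punctured sphere follows from \cite{GHKS,B}. In both cases the variety is a cubic surface.

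\paragraph{The scope of the theorem.}
If $U_{G,h}$ is singular, the conjecture leaves the definition of the mirror open. We use the counts of Keel and Yu in the smooth locus, and do not compare them with orbifold Gromov--Witten invariants. We work with connected components on both sides. Our proof does not cover $n\leq 1$, or reductive groups which are not products of simple ones.

\subsection{Definitions}\label{secdef}

\paragraph{Counts of rational curves.}
Let $k\subset\C$ be a countable algebraically closed field. Let $U$ be a normal affine variety over $k$ containing an open torus $T$, with character lattice $\Lambda$ and cocharacter lattice $M$. We write $z^e$ for the character $e\in\Lambda$. Assume that the invariant volume form of $T$ extends to a nowhere vanishing form on the smooth locus $U^{\rm sm}$. Then $M$ is the set of integral tropical points of $U$. Write $U-T$ as a union of reduced divisors $E_i$, $i\in I$, without common components.

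Take $p_1,\dots,p_s\in M$ with $s\geq2$, distinct points $x_1,\dots,x_s\in k$, and a point $Q\in T(\C)$ generic over $k$. For $d\in\Z_{\geq0}^I$ let $N_d(p_1,\dots,p_s)$ be the number of maps
\[
f:\PP^1-\{x_1,\dots,x_s\}\longrightarrow U^{\rm sm}
\]
such that
\[
f(\infty)=Q,\qquad {\rm ord}_{x_j}f^*z^e=\pr{e,p_j}\ \ \forall e\in\Lambda,\qquad \deg f^*E_i=d_i.
\]
Set $\pr{p_1,\dots,p_s}_U:=\sum_dN_d(p_1,\dots,p_s)\,t^d$.

\begin{definition}\label{defmirror}
A mirror algebra of $U$ is a commutative $\C[t_i^{\pm1}]$-algebra with a basis $\{\vartheta_p\}_{p\in M}$ such that $\vartheta_0=1$, and the coefficient of $\vartheta_0$ in $\vartheta_{p_1}\cdots\vartheta_{p_s}$ is $\pr{p_1,\dots,p_s}_U$.
\end{definition}

A mirror algebra is unique if it exists. Indeed, $\pr{p,p'}_U$ is $\delta_{p+p',0}$ plus terms of positive degree in $t$. Looking at the terms of lowest degree, we see that this bilinear form is non-degenerate. So the counts with $s=2,3$ determine the product.

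\paragraph{Cluster leaves.}
Let $e_i\in\Lambda$ and $v_i\in M$, $i\in I$, be vectors spanning $\Lambda_\Q$ and $M_\Q$. Assume that $\varepsilon_{ij}:=\pr{e_i,v_j}$ satisfies $r_i\varepsilon_{ij}=-r_j\varepsilon_{ji}$ for some positive integers $r_i$. Let $c_i\in k^*$ be constants such that
\begin{equation}\label{gen}
0\neq d\in\Z^I,\quad \sum d_ie_i=0\qquad\Longrightarrow\qquad \prod c_i^{d_i}\ \mbox{is not a root of unity}.
\end{equation}
Let $T_i$ be the torus with the characters $z^e(z^{e_i}-c_i)^{-\pr{e,v_i}}$, $e\in\Lambda$. We say that $U$ is a \emph{cluster leaf} for these data if $T$ and the $T_i$ are open in $U$ and cover it outside codimension two. Then $E_i$ is the closure of $\{z^{e_i}=c_i\}\subset T_i$. The function $z^e$ has order $\pr{e,v_i}$ along it. So a common component of $E_i$ and $E_j$ would force $e_i$ and $e_j$ to be proportional, and \eqref{gen} excludes this.

Exchanging the roles of the $e_i$ and the $v_i$, we get an algebra
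\begin{equation}\label{B}
\mathcal B:=\C[t^{\pm1}][M]\ \cap\ \bigcap_{i\in I}\ \bigoplus_{m\in M}\C[t^{\pm1}]\cdot z^m(1+t_iz^{v_i})^{-\pr{e_i,m}}.
\end{equation}

\subsection{Cluster leaves, theta functions and earlier work}

Theorem \ref{main} has a geometric part and an enumerative part.

In Section \ref{secgeo} we show that $U_{G,h}$ is a cluster leaf, and that the lattices $\Lambda$ for $G$ and $G^\vee$ are dual to each other. This is a Betti analog of the duality of Prym varieties. It identifies ${\rm Spec}\,\mathcal B$ with a pull back of $\cM_{G^\vee}$. The enumerative part is the following result.

\begin{theorem}\label{enum}
Let $U$ be a cluster leaf. Assume that the Donaldson--Thomas transformation for the matrix $-\varepsilon^T$ is a cluster transformation, i.e.\ that this matrix has a reddening sequence. Then $\mathcal B$, with its theta basis, is the mirror algebra of $U$.
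\end{theorem}

Results of this type are known. Keel and Yu \cite{KY} proved one for skew-symmetric cluster Poisson varieties with smooth affine hull. Mandel \cite{M2} expressed theta functions by log Gromov--Witten invariants of symplectic leaves, and by naive counts in many cases. Arg\"uz and Bousseau \cite{AB} compared Gross--Siebert mirrors of cluster varieties with their Fock--Goncharov duals. We need naive counts on the affine variety itself, which may be singular, with no primitivity assumption on $e_i$ or $v_i$. So we give a direct proof in Sections \ref{seccurves} and \ref{sectheta}. Its tropical part follows \cite{GPS,M1}.

\section{Relative character varieties are cluster leaves}\label{secgeo}

In Section \ref{secrec} we recall the cluster structure for the adjoint group. In Section \ref{secsc} we lift it to the simply connected group. In Section \ref{secdual} we compare Langlands dual groups.

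\subsection{Framed and decorated local systems}\label{secrec}

Let $\mathcal X$ be the moduli stack of $G_\ad$-local systems on $S$ with an invariant flag at each puncture. Let $\mathcal A$ be the moduli space of twisted $G_\rsc$-local systems with an invariant decorated flag at each puncture. We use the following known results.

\begin{theorem}\label{known}
Assume \eqref{adm}.
\begin{enumerate}
\item {\rm\cite{FG,GS2}} The pair $(\mathcal A,\mathcal X)$ is a cluster ensemble with a skew-symmetrizable exchange matrix $(\varepsilon_{ij})_{i,j\in I}$ and no frozen variables. The cluster tori of $\mathcal X$ are open substacks. The projection $p:\mathcal A\to\mathcal X$ is given by $p^*X_i=\prod_jA_j^{\varepsilon_{ij}}$. Mapping classes and outer automorphisms act by cluster transformations. The matrix for the dual root system is $\varepsilon^\vee=-\varepsilon^T$.
\item {\rm\cite{Sh}} The algebra $\mathcal O(\mathcal X)$ consists of the rational functions which are Laurent polynomials in every cluster.
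\item {\rm(\cite[Theorem 1.3]{GS1} in type A, \cite{GS2} in general.)} The Donaldson--Thomas transformation of $\mathcal X$ is a cluster transformation.
\end{enumerate}
\end{theorem}

In part 2 it suffices to take one cluster and its $|I|$ neighbors \cite[Theorem 3.9]{GHK}.

\subsection{The simply connected group}\label{secsc}

\begin{lemma}\label{normal}
The variety $\cM_\rsc$ is irreducible and normal. The $H^1(S,Z_\rsc)$-invariant functions on it form the algebra $\mathcal O(\mathcal X)$.
\end{lemma}

\begin{proof}
Let $R={\rm Hom}(\pi_1S,G_\rsc)\cong G_\rsc^{2g+n-1}$ and $\widetilde R=R\times_{(H/W)^n}H^n$. Then $\cM_\rsc=\widetilde R/\!/G_\rsc$. The scheme $\widetilde R$ is finite and flat over $R$, so it is Cohen--Macaulay.

Let $R^\circ\subset R$ be the locus where all monodromies $g_q$ at the punctures are regular, and at most one of them is not semisimple. Since $n\geq2$, each $g_q$ is a coordinate on $R$ for a suitable basis of $\pi_1S$. On any fiber of $g_q$, another monodromy $g_{q'}$ is generically regular semisimple. If $n\geq3$ it is an independent coordinate, and if $n=2$ we use that the commutator map is dominant. Non-regular elements have codimension three in $G_\rsc$. So $R-R^\circ$ has codimension at least two.

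The map $G_\rsc\to H/W$ is smooth at regular elements. Hence $\widetilde R$ is smooth over $R^\circ$, and therefore normal. It has only one point over the trivial representation, so it is connected.

An invariant flag of a regular element is the same thing as a lift of its class from $H/W$ to $H$. So a function on $\mathcal X$ gives an invariant function on $\widetilde R$ over $R^\circ$, which extends by normality. Conversely, invariant functions on $\widetilde R$ pull back to $\mathcal X$.
\end{proof}

Fix a cluster torus of $\mathcal X$, with character lattice $\Z^I$. Passing to framed $G_\rsc$-local systems, we get an \'etale cover of it with the group $H^1(S,Z_\rsc)$. The cover is connected by Lemma \ref{normal}. So it is a torus $T_N$, whose character lattice satisfies
\[
\Z^I\subset N\subset|Z_\rsc|^{-1}\Z^I.
\]
We write $X^\nu$ for the character $\nu\in N$. Define functionals $v_j$ on $\Q^I$ by $\pr{\nu,v_j}=\sum_i\nu_i\varepsilon_{ij}$. Let $V$ be the quotient of $\Q^I$ by their common kernel, and $e_i\in V$ the images of the basis vectors. Set
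\[
\Lambda_\ad:=\sum_i\Z e_i,\qquad \Lambda_\rsc:=\{e\in V~|~\pr{e,v_j}\in\Z\ \ \forall j\}.
\]

\begin{proposition}\label{lattice}
\begin{enumerate}
\item The image of $N$ in $V$ is $\Lambda_\rsc$.
\item The kernel $K$ of $N\to V$ is the character lattice of $H^n$. That is, the functions $X^\kappa$, $\kappa\in K$, are the pull backs of the characters of $H^n$, up to factors in $\overline\Q^*$.
\item One has
\begin{equation}\label{OM}
\mathcal O(\cM_\rsc)=\C[N]\ \cap\ \bigcap_{i\in I}\ \bigoplus_{\nu\in N}\C\cdot X^\nu(1+X_i)^{-\pr{\nu,v_i}}.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
1. A nowhere vanishing vector field on $S$ identifies twisted local systems with ordinary ones. So $p$ lifts to a map from the cluster torus of $\mathcal A$ to $T_N$. It is a translate of a homomorphism, which acts on characters by $\nu\mapsto(\pr{\nu,v_j})_j\in\Z^I$. Its general fiber is irreducible, since $H^n$ acts transitively on the decorations of a given framing. Therefore the image of $N$ in $\Z^I$ is saturated. This is the claim.

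2. The fibers just considered have dimension ${\rm rk}\,K$. So ${\rm rk}\,K\leq\dim H^n$. A character of $H^n$ is a unit on $T_N$ which is constant on the image of $\mathcal A$. So it is proportional to $X^\kappa$ for some $\kappa\in K$.

Take a puncture $q$ and a simple root $\alpha$. In the corresponding ${\rm SL}_2$, the product
\[
\begin{pmatrix}1&1\\0&1\end{pmatrix}\begin{pmatrix}1&0\\(u-1)^2/u&1\end{pmatrix}
\]
has eigenvalues $u^{\pm1}$. If $n\geq3$, take the two factors as the monodromies at two other punctures. If $n=2$, then $g\geq1$, and we write the first factor as a commutator. We get a map $\C^*\to\cM_\rsc$ whose projection to $H^n$ is $\alpha^\vee(u)$ at $q$, and $1$ at the other punctures.

These cocharacters form a basis of the cocharacter lattice of $H^n$. Hence the character lattice of $H^n$ embeds into $K$, and the index is finite. Suppose that $l\kappa$ is a character $\chi$ of $H^n$, where $l\geq1$. Then $X^\kappa$ is a unit on the normal variety $\cM_\rsc$. Restricting it to our curves, we see that $\chi$ is divisible by $l$. So the index is one.

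3. The algebra $\mathcal O(\mathcal X)$ is the intersection of $|I|+1$ Laurent rings. By Lemma \ref{normal}, $\mathcal O(\cM_\rsc)$ is its integral closure in $\C(T_N)$. An element is integral over a normal domain if and only if its characteristic polynomial has coefficients in it. So $\mathcal O(\cM_\rsc)$ is the intersection of the integral closures of these Laurent rings. By the mutation formula, they are the rings in \eqref{OM}.
\end{proof}

By parts 1 and 2, the group $\Lambda_\rsc/\Lambda_\ad=N/(\Z^I+K)$ is dual to the subgroup of $H^1(S,Z_\rsc)$ which acts trivially on $H^n$:
\begin{equation}\label{quot}
\Lambda_\rsc/\Lambda_\ad={\rm Hom}\bigl(H^1(\overline S,Z_\rsc),\C^*\bigr).
\end{equation}
Let $\Lambda_G\subset\Lambda_\rsc$ be the sublattice of the elements trivial on $H^1(\overline S,Z)$, and $N_G\subset N$ its preimage. Then $\mathcal O(\cM_G)$ is given by \eqref{OM} with $N_G$ in place of $N$.

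\begin{corollary}\label{leaf}
For generic $h$, the variety $U_{G,h}$ is a cluster leaf for the lattice $\Lambda_G$ and the vectors $e_i,v_i$.
\end{corollary}

\begin{proof}
The variety $U_{G,h}$ is normal, being a geometric generic fiber of a normal variety. All local systems in it are irreducible, since a reduction to a proper parabolic subgroup would give a multiplicative relation between the coordinates of $h$. So $U_{G,h}$ is a geometric quotient. The framing is determined by $h$. Hence the fibers over $h$ of our $|I|+1$ tori are open subsets of $U_{G,h}$.

Passing to the generic fiber is flat, so it commutes with the intersection in \eqref{OM}. Thus the union of these open subsets has the same regular functions as the normal affine variety $U_{G,h}$. So its complement has codimension at least two.

The fiber of the initial torus is a torus $T$ with character lattice $\Lambda_G$, once we choose an origin. We have $X_i=-c_i^{-1}z^{e_i}$ on it for some constants $c_i$. If $\sum d_ie_i=0$ and $d\neq0$, then $d\in K$, and $\prod c_i^{d_i}$ is transcendental. This gives \eqref{gen}. Finally, mutations preserve the volume form up to sign.
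\end{proof}

\subsection{Langlands duality of the lattices}\label{secdual}

Since $\varepsilon^\vee=-\varepsilon^T$, we can identify $V^\vee$ with the dual space $V^*$ by
\begin{equation}\label{ident}
e_i^\vee=-v_i,\qquad v_i^\vee=e_i.
\end{equation}

\begin{proposition}\label{dual}
The lattice dual to $\Lambda_G$ is $\Lambda_{G^\vee}$, for a suitable presentation $G^\vee=G^\vee_\rsc/Z^\vee$.
\end{proposition}

\begin{proof}
By the definitions, $\Lambda_\ad^*=\Lambda^\vee_\rsc$ and $\Lambda_\rsc^*=\Lambda^\vee_\ad$. This settles the cases when $G$ is adjoint or simply connected. By \eqref{quot}, it also settles the case $g=0$.

Suppose that $Z_\rsc$ is cyclic of order $ll'$, where $l=|Z|$. Then $|Z^\vee|=l'$. By \eqref{quot}, $\Lambda_G=\Lambda_\ad+l\Lambda_\rsc$. So $\Lambda_G^*/\Lambda_\ad^\vee$ is the $l$-torsion subgroup of $\Lambda^\vee_\rsc/\Lambda^\vee_\ad\cong(\Z/ll')^{2g}$. It consists of the multiples of $l'$. Therefore $\Lambda_G^*=\Lambda^\vee_\ad+l'\Lambda^\vee_\rsc=\Lambda_{G^\vee}$.

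It remains to consider type ${\rm D}_{2l}$ with $|Z|=2$. Here $\varepsilon^\vee=\varepsilon$, and duality is given by a perfect pairing on the group \eqref{quot}. Mutations preserve the lattices and the skew form. They multiply each $X^\nu$ by an $H^1(S,Z_\rsc)$-invariant function, so they preserve the identification \eqref{quot} too. Hence the pairing is invariant under mapping classes and outer automorphisms.

The mapping class group acts absolutely irreducibly on $H^1(\overline S,\Z/2)$. So the only invariant subgroups of order $2^{2g}$ in \eqref{quot} are the three which come from the subgroups $Z$ of order two. Duality permutes them. If $l=2$, the three quotients of $G_\rsc$ are isomorphic. If $l>2$, duality fixes the one invariant under the outer automorphism, which gives ${\rm SO}_{4l}$. The other two give isomorphic half-spin groups. Each of these groups is isomorphic to its Langlands dual.
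\end{proof}

\section{Rational curves in a cluster leaf}\label{seccurves}

Let $U$ be a cluster leaf. In Section \ref{seceq} we describe the curves in $U$ by explicit equations. In Section \ref{seccoll} we express the number of solutions by the degrees of some maps to tori.

\subsection{Equations of the curves}\label{seceq}

A \emph{weighted set} is a finite set $A$ whose elements have colors $i(a)\in I$ and weights $k_a\geq1$. We put
\[
e_a=e_{i(a)},\qquad c_a=c_{i(a)},\qquad v_a=k_av_{i(a)},\qquad r_a=k_ar_{i(a)}.
\]
Fix $p_j$, $x_j$ and $Q$ as in Section \ref{secdef}. Call $A$ \emph{balanced} if $\sum p_j+\sum v_a=0$. Let $C_A\subset\C^A$ be the space of points $w_a$ distinct from each other and from the $x_j$. For a balanced $A$, a point of $C_A$ defines a rational map to $T$:
\begin{equation}\label{f}
f(\zeta)=Q\prod_j(\zeta-x_j)^{p_j}\prod_a(\zeta-w_a)^{v_a}.
\end{equation}
Since $\pr{e_a,v_a}=0$, the function $z^{e_a}\circ f$ is a unit at $w_a$. Its values there give a map $\Phi_A:C_A\to(\C^*)^A$. Let $\sigma(A)$ be the number of solutions in $C_A$ of the equations
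\begin{equation}\label{eq}
(z^{e_a}\circ f)(w_a)=c_a,\qquad a\in A.
\end{equation}

We will apply the next lemma to several tori, so we state it in general.

\begin{lemma}\label{free}
Let $T$ be any torus over $k$, and $s\geq0$. Let $e_a$ be non-zero characters and $v_a$ non-zero cocharacters with $\pr{e_a,v_a}=0$ and $\sum p_j+\sum v_a=0$. Let $c_a,x_j\in k$. Suppose that $Q$ is generic over $k$, and that $w\in C_A$ solves \eqref{eq}. Then:
\begin{enumerate}
\item The Jacobian matrix of \eqref{eq} at $w$ is invertible.
\item The derivative $\lambda_a$ of $\log(z^{e_a}\circ f)$ at $w_a$ is not zero.
\item The leading coefficient of $f$ at $x_j$ is a generic point of $T$. The leading coefficient at $w_a$ is a generic point of a component of $\{z^{e_a}=c_a\}$, modulo the subtorus generated by $v_a$.
\item If at most one $p_j$ is non-zero, then $f$ is constant.
\end{enumerate}
\end{lemma}

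\begin{proof}
Let $\mathcal E$ be the sheaf of ${\rm Lie}(T)$-valued functions on $\PP^1$ which are regular away from the $w_a$, and near $w_a$ have the form
\[
-\frac{\alpha_av_a}{\zeta-w_a}+\varphi(\zeta),\qquad \varphi\ \mbox{regular},\qquad \pr{e_a,\varphi(w_a)}+\alpha_a\lambda_a=0.
\]
It is an $\mathcal O$-module, since $\pr{e_a,v_a}=0$. We allowed one pole and imposed one condition at each $w_a$. So $\mathcal E$ is a vector bundle of degree zero.

Let $\delta$ be a derivation of $\C$ over $k$, acting on the coefficients of $f$. Applying it to \eqref{eq}, we see that $\delta\log f$ is a section of $\mathcal E$, with $\alpha_a=\delta w_a$. Since $Q$ is generic, these sections span the fiber at $\infty$. A generically generated bundle of degree zero is trivial. So $\mathcal E$ is trivial, and the sections $\delta\log f$ span each of its fibers.

1. A vector $(\alpha_a)$ in the kernel gives a section $-\sum\alpha_av_a/(\zeta-w_a)$ vanishing at $\infty$. So it is zero.

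2. Suppose that $\lambda_a=0$. Then $\delta\lambda_a=0$. This says that all sections $\delta\log f$ are killed by the functional $\pr{e_a,\varphi'(w_a)}+\alpha_a\lambda'_a$, where $\lambda_a'$ is the second derivative of $\log(z^{e_a}\circ f)$ at $w_a$. The functional kills $(\zeta-w_a)\mathcal E$, so it is defined on the fiber. It is non-zero on the local section $(\zeta-w_a)m$ if $\pr{e_a,m}\neq0$. This is a contradiction.

3. Applying $\delta\log$ to the leading coefficient at $x_j$, we get the value of $\delta\log f$ at $x_j$. These values span ${\rm Lie}(T)$, so the transcendence degree is maximal. At $w_a$ we get $\varphi(w_a)$ plus a vector proportional to $\alpha_a$. For any $m\in e_a^\perp$ there is a global section which agrees with the constant $m$ in the fiber at $w_a$. It has $\alpha_a=0$ and $\varphi(w_a)\equiv m$ modulo $v_a$. The claim follows.

4. Let $\xi\neq0$ be a vector field on $\PP^1$ vanishing at $\infty$, and at the point $x_j$ with $p_j\neq0$ if there is one. Then $\xi(\log f)$ is a section of $\mathcal E$ vanishing at $\infty$. So it is zero.
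\end{proof}

Let $A_d$ be the weighted set with $d_i$ elements of color $i$, all of weight one.

\begin{proposition}\label{curves}
One has $N_d(p_1,\dots,p_s)=\sigma(A_d)/\prod d_i!$ if $A_d$ is balanced. Otherwise it is zero.
\end{proposition}

\begin{proof}
Let $f$ be one of the maps to be counted. Take a normal crossing compactification $(Y,D)$ of $U^{\rm sm}$ over $k$. The derivations of $\C$ over $k$ give sections of $f^*T_Y(-\log D)$ which span the fiber at $\infty$. The volume form has logarithmic poles, so this bundle has degree at most zero. Hence it is trivial, and our sections span every fiber.

Let $f(w)\in U-T$, and let $F$ be the closure of this point over $k$. For every $\delta$, the vector $(\delta f)(w)+f'(w)\,\delta w$ is tangent to $F$. So $F$ is a divisor, and $f$ is transversal to it. Thus $f$ meets $U-T$ only transversally, at generic points of the $E_i$. Therefore it has the form \eqref{f} with $A=A_d$, and satisfies \eqref{eq}.

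Conversely, take a solution of \eqref{eq}. By Lemma \ref{free}(2), the function $z^{e_a}\circ f-c_a$ has a simple zero at $w_a$. So $f$ extends over $w_a$ as a map to $T_{i(a)}$, transversal to $E_{i(a)}$. The factorials count the labelings of the points $w_a$.
\end{proof}

\subsection{Collisions of the points $w_a$}\label{seccoll}

Points of the same color have equal constants $c_a$. So $(c_a)$ is not a general value of $\Phi_A$. The next proposition measures the difference.

Let $\pi$ be a partition of $A$ into blocks, each of one color. Denote by $A/\pi$ the weighted set of its blocks, where the weight of a block is the sum of the weights of its elements. We put $\deg\Phi_A=0$ if $\Phi_A$ is not dominant.

\begin{proposition}\label{coll}
For a balanced $A$ one has $\deg\Phi_A=\sum_\pi\sigma(A/\pi)$.
\end{proposition}

\begin{proof}
There is a non-degenerate skew form $\omega$ on $M_\Q$ with $\omega(v_i,m)=r_i\pr{e_i,m}$. For $B\subset A$ let $r(B)\in\Z^I_{\geq0}$ have the $i$-th coordinate $\sum r_a$, the sum over the elements of $B$ of color $i$. Set
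\[
v_B=\sum_{a\in B}v_a,\qquad \widehat e_B=\sum_{a\in B}r_ae_a=\omega(v_B,\cdot),\qquad \widehat c_B=\prod_{a\in B}c_a^{r_a}.
\]

Replace $c_a$ in \eqref{eq} by $c_a(1+\gamma_ay)$, where the $\gamma_a$ are general complex numbers. The new system has exactly $\deg\Phi_A$ solutions over the field of Puiseux series in $y$. Take one of them. We claim that, as $y\to0$, the points $w_a$ have finite limits different from the $x_j$, and that only points of the same color collide.

Suppose that an open disc contains the points $w_a$, $a\in B$, where $B\neq\emptyset$, and no other points $w_a$ or $x_j$. Raise the $a$-th equation to the power $r_a$, and multiply over $a\in B$. The factors $w_a-w_b$ with $a,b\in B$ cancel up to sign, since $\omega$ is skew. Let $f^B$ be the product \eqref{f} with the factors from $B$ omitted. Then, for any $w$ in the disc,
\begin{equation}\label{limit}
z^{\widehat e_B}(f^B(w))=\pm\widehat c_B\,(1+o(1)).
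\end{equation}
In particular $v_B\neq0$, by \eqref{gen}. So in the limit $B$ behaves as a single point with the data $(\widehat e_B,v_B,\pm\widehat c_B)$.

\paragraph{1. No point goes to infinity.}
Otherwise rescale $\zeta$ so that the largest $w_a$ has a finite non-zero limit. All $x_j$ tend to zero. The limit of $f$ is a map of the form \eqref{f}, with the same $Q$ and the single point $x=0$. It is not constant, and by \eqref{limit} it satisfies equations of the form \eqref{eq}. This contradicts Lemma \ref{free}(4).

So $f$ itself has a limit $f_0$, and Lemma \ref{free} applies to it.

\paragraph{2. No point tends to $x_j$.}
Let $m$ be the order of $f_0$ at $x_j$, and $Q'$ its leading coefficient. It is generic by Lemma \ref{free}(3). Suppose that some points tend to $x_j$. Put $\zeta=x_j+y^\rho\eta$, with $\rho>0$ chosen so that these points have finite limits in $\eta$, not all zero. Then
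\[
f=y^{\rho m}f_1(\eta)(1+o(1)),\qquad f_1(\eta)=Q'\,\eta^{m'}\prod_l(\eta-\eta_l)^{v_{B_l}},
\]
where $B_l$ is the set of points with the limit $\eta_l\neq0$. Equation \eqref{limit} for $B_l$ gives $\pr{\widehat e_{B_l},m}=0$.

Project $f_1$ to the quotient of $T$ by the subtorus generated by $m$. The projection has a generic value at $\infty$. Discard the points $\eta_l$ at which it has order zero. Then Lemma \ref{free}(4) shows that the projection is constant. Now \eqref{limit} says that $z^{\widehat e_{B_l}}(Q')=\pm\widehat c_{B_l}$. This is impossible, since $\widehat e_{B_l}\neq0$ and $Q'$ is generic.

\paragraph{3. Colliding points have the same color.}
Let $B$ be the set of points with a given limit, $|B|\geq2$. Rescale around one of them so that $B$ splits into groups $B_1,B_2,\dots$ with distinct finite limits $\eta_l$. Then, with $\rho>0$,
\begin{equation}\label{bubble}
f=y^{\rho v_B}f_1(\eta)(1+o(1)),\qquad f_1(\eta)=Q'\prod_l(\eta-\eta_l)^{v_{B_l}}.
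\end{equation}
By Lemma \ref{free}(3), the point $Q'$ is generic in a component of $\{z^{\widehat e_B}=\pm\widehat c_B\}$, modulo the subtorus generated by $v_B$.

Equation \eqref{limit} for $B_l$ gives $\omega(v_{B_l},v_B)=0$. So $f_1$ stays in this component, and projects to a torus with the space of rational cocharacters $v_B^\perp/\Q v_B$. The form $\omega$ is non-degenerate on this space. As in Step 2, the projection is constant. Therefore $v_{B_l}=\mu_lv_B$ for some $\mu_l\in\Q$.

Now \eqref{limit} says that $z^{\widehat e_{B_l}}(Q')=\pm\widehat c_{B_l}$. We compare it with $z^{\widehat e_B}(Q')=\pm\widehat c_B$, and get from \eqref{gen} that
\[
r(B_l)=\mu_l\,r(B).
\]
In particular $\mu_l>0$. So near $B_l$ the map $f$ again has the form \eqref{bubble}, with a positive exponent $\rho$, and with the same $Q'$ modulo the subtorus. We repeat the argument until the groups are single points. It follows that $r(\{a\})$ is proportional to $r(B)$ for every $a\in B$. So $B$ has one color.

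\paragraph{4. Counting the solutions.}
Equations \eqref{eq} are regular where points of the same color collide, since $\pr{e_i,v_i}=0$. So every Puiseux solution tends to a solution for some $A/\pi$.

Conversely, view a solution for $A/\pi$ as a point of $\C^A$. Let $(\alpha_a)$ be in the kernel of the Jacobian matrix there. If $a,b$ are in one block, the difference of their linearized equations is $\lambda(\alpha_a-\alpha_b)=0$, where $\lambda\neq0$ by Lemma \ref{free}(2). So $\alpha$ is constant on the blocks, and it vanishes by Lemma \ref{free}(1). Thus the solution has a unique Puiseux lift. The points of the lift are distinct, since the $\gamma_a$ are distinct.
\end{proof}

\begin{corollary}\label{count}
Summing over the isomorphism classes of balanced weighted sets, one has
\begin{equation}\label{sum}
\pr{p_1,\dots,p_s}_U=\sum_A\frac{\deg\Phi_A}{|{\rm Aut}\,A|}\prod_{a\in A}\frac{(-1)^{k_a-1}}{k_a}\,t_{i(a)}^{k_a}.
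\end{equation}
\end{corollary}

\begin{proof}
Apply Proposition \ref{coll} to all $A_d/\pi$. M\"obius inversion in the lattice of partitions gives
\[
\sigma(A_d)=\sum_\pi\deg\Phi_{A_d/\pi}\prod_{B\in\pi}(-1)^{|B|-1}(|B|-1)!.
\]
The number of $\pi$ with $A_d/\pi\cong A$ is $\prod d_i!/(|{\rm Aut}\,A|\prod k_a!)$. It remains to use Proposition \ref{curves}.
\end{proof}

\section{Theta functions count rational curves}\label{sectheta}

In Section \ref{secscat} we recall theta functions, and reduce their products to a square-free situation. In Section \ref{sectrop} we calculate $\deg\Phi_A$ tropically and prove Theorem \ref{enum}.

\subsection{Scattering diagrams}\label{secscat}

For $v\in M$ let $\partial_v$ be the derivation $z^m\mapsto\omega(v,m)z^{m+v}$. One has $[\partial_v,\partial_{v'}]=\omega(v,v')\partial_{v+v'}$. For $m\in M$ and $d\in\Z^I_{\geq0}$ set
\[
\overline m=(\pr{e_i,m})_i\in\R^I,\qquad v(d)=\sum d_iv_i,\qquad d^\perp=\Bigl\{\theta\in\R^I~\Big|~\sum d_ir_i\theta_i=0\Bigr\}.
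\]
We consider scattering diagrams in $\R^I$. The logarithm of the automorphism attached to a wall in $d^\perp$ is a sum of terms of degrees proportional to $d$. The term of degree $d$ is a multiple of $\partial_{v(d)}$. We use two facts from \cite[Sections 1 and 3]{GHKK}.

\begin{itemize}
\item[(a)] A consistent diagram is determined by its \emph{initial data}, which can be arbitrary. These are the terms of degree $d$ at the general points of $d^\perp$ near $\overline{v(d)}$, for all $d$.
\item[(b)] Broken lines ending at a general point $\theta$ define a series $\vartheta_{p,\theta}=z^p+\cdots$. These series are related by wall crossing. For $d\neq0$, the term of degree $d$ vanishes when $\theta$ is near $\overline{p+v(d)}$.
\end{itemize}

The last statement holds because the final segment of such a broken line, followed backwards, crosses no wall. The properties in (b) determine the theta functions. Indeed, the lowest term of the difference of two such families does not depend on $\theta$.

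Wall crossing preserves the coefficient of $z^0$, since $\partial_v(z^{-v})=0$. Denote this coefficient by ${\rm CT}$. By (b), we have ${\rm CT}(\vartheta_p)=\delta_{p,0}$.

Take the diagram with the initial data $\tau_{ik}\,\partial_{kv_i}/(kr_i)$, where $i\in I$, $k\geq1$, and the $\tau_{ik}$ are variables. Set
\[
P(\tau):={\rm CT}(\vartheta_{p_1}\cdots\vartheta_{p_s}).
\]
The cluster scattering diagram has the initial automorphisms $z^m\mapsto z^m(1+t_iz^{v_i})^{\pr{e_i,m}}$. So it is the specialization
\begin{equation}\label{spec}
\tau_{ik}=(-1)^{k-1}t_i^k/k.
\end{equation}

\paragraph{The square-free diagram.}
The monomials of $P$ correspond to balanced weighted sets. Fix such a set $A$, and take variables $u_a$ with $u_a^2=0$. Repeat the construction with $(e_a,v_a,r_a)_{a\in A}$ in place of $(e_i,v_i,r_i)_{i\in I}$, and with the initial data $u_a\partial_{v_a}/r_a$. We get a diagram $\mathfrak D_A$ in $\R^A$. Its walls lie in the hyperplanes
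\[
\theta(B):=\sum_{a\in B}r_a\theta_a=0,\qquad B\subset A.
\]
They carry automorphisms $\exp\bigl(F_B(\theta)u_B\partial_{v_B}\bigr)$, where $u_B=\prod_{a\in B}u_a$. Let $P_A$ be the coefficient of $u_A$ in ${\rm CT}(\vartheta_{p_1}\cdots\vartheta_{p_s})$ for $\mathfrak D_A$.

\begin{lemma}\label{polar}
The coefficient of $\prod_{a}\tau_{i(a),k_a}$ in $P$ is $P_A/|{\rm Aut}\,A|$.
\end{lemma}

\begin{proof}
Map $\R^I$ to $\R^A$ by $\theta_a=\theta_{i(a)}$, and shift the image by a small general vector. The path ordered products of $\mathfrak D_A$ define a consistent diagram in $\R^I$. The map sends each $\overline m\in\R^I$ to $\overline m\in\R^A$. So by (a) this is the diagram obtained by substituting for $\tau_{ik}$ the sum of the $u_a$ of color $i$ and weight $k$. By (b), its theta functions are the restrictions of those of $\mathfrak D_A$. The substitution multiplies the coefficient in question by $|{\rm Aut}\,A|$.
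\end{proof}

\subsection{Proof of Theorem \ref{enum}}\label{sectrop}

The next proposition is a form of the tropical formula of \cite{M1}.

\begin{proposition}\label{trop}
One has $P_A=\deg\Phi_A$.
\end{proposition}

\begin{proof}
Fix a general $\theta\in\R^A$. We show that both sides count the same trees.

\paragraph{The left side.}
One has $F_{\{a\}}=1/r_a$. If $|B|\geq2$, then $F_B$ vanishes near $\overline{v_B}$. Start at a general point of the hyperplane of $B$, and move in the direction $\overline{v_B}$. The function $F_B$ changes only where $\theta(B')=\theta(B'')=0$ for a splitting $B=B'\sqcup B''$. By consistency and the commutator formula, it drops there by $|\omega(v_{B'},v_{B''})|F_{B'}F_{B''}$.

Now follow the $s$ broken lines backwards from $\theta$. A segment with the exponent $m$ has the direction $\overline m$, and a bend at the wall of $B$ contributes $|\omega(v_B,m)|F_B$. Expand all $F_B$ by the recursion above.

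We get a sum over rooted trees with leaves labeled by $A\sqcup\{1,\dots,s\}$. The root has $s$ branches, the $j$-th one containing the leaf $j$, and the other vertices are trivalent. For an edge $E$, let $m_E$ be the sum of the vectors $v_a$ and $p_j$ at the leaves beyond $E$. For a bounded edge $E$, choose a branch at its outer end containing no leaf $j$, and let $B_E\subset A$ be its set of leaves. There are $|A|$ bounded edges.

Give them lengths $\ell_E$. Put the root at $\theta$, and let $E$ be the vector $\ell_E\overline{m_E}$. The tree contributes if there are positive lengths such that
\begin{equation}\label{cond}
\mbox{the outer end of each bounded edge $E$ lies on the hyperplane of $B_E$.}
\end{equation}
Its contribution is
\begin{equation}\label{weight}
\prod_E|\omega(v_{B_E},m_E)|\ \Big/\ \prod_ar_a.
\end{equation}

\paragraph{The right side.}
The space $C_A$ is the complement of a hyperplane arrangement. Its tropicalization is the fan of metric trees with the leaves $w_a,x_j,\infty$ in which the paths to $x_1,\dots,x_s,\infty$ separate at one vertex, the root. In a maximal cone the root has $s+1$ branches and the other vertices are trivalent. The cone has multiplicity one, and the edge lengths are integral coordinates on it. The tropicalization of $\Phi_A$ is
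\[
\Phi_A^t(\ell)_a=\sum_{E\ \text{on the path from the root to}\ a}\ell_E\,\pr{e_a,m_E}.
\]
By the multiplicity formula \cite[Theorem 1.1]{ST}, $\deg\Phi_A$ is the sum of $|\det\Phi_A^t|$ over the maximal cones whose image contains $-\theta$.

Let $B\subset A$ be the set of all leaves of a branch. Since $\omega(v_{B'},v_{B'})=0$ for all $B'$, the edges of this branch do not contribute to $\sum_{a\in B}r_a\Phi^t_A(\ell)_a$. So this sum equals $\sum\ell_E\,\omega(v_B,m_E)$, taken over the path from the root to the base of the branch.

Suppose that some branches are attached to the path from the root to $\infty$, and let $B$ be the set of all their leaves. Then $\sum_{a\in B}r_a\Phi_A^t(\ell)_a=\sum\ell_E\,\omega(m_E,m_E)=0$, where $E$ runs over the bounded edges on that side of the root. So the cone does not contribute.

The remaining cones are the trees considered above. The characteristic vectors of the sets $B_E$ form a basis of $\Z^A$. Multiply the equations $\theta_a+\Phi^t_A(\ell)_a=0$ by $r_a$, and sum them over each $B_E$. We get exactly the conditions \eqref{cond}. This system is triangular in the $\ell_E$, with the diagonal entries $\omega(v_{B_E},m_E)$. Therefore $|\det\Phi^t_A|$ equals \eqref{weight}.
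\end{proof}

Lemma \ref{polar}, Proposition \ref{trop} and \eqref{spec} give the right side of \eqref{sum}. So the theta functions of the cluster scattering diagram satisfy
\begin{equation}\label{CT}
{\rm CT}(\vartheta_{p_1}\cdots\vartheta_{p_s})=\pr{p_1,\dots,p_s}_U.
\end{equation}

It remains to show that they form a basis of $\mathcal B$. Embed $M$ into $\Z^I$ by $m\mapsto\overline m$. Formula \eqref{B} with $\Z^I$ in place of $M$ defines the upper cluster algebra with principal coefficients for the Langlands dual matrix \cite[Corollaries 1.7 and 1.9]{BFZ}. If the Donaldson--Thomas transformation is cluster, then all theta functions are Laurent polynomials, and they form a basis of this algebra over $\C[t^{\pm1}]$. See \cite[Section 8]{GHKK} and \cite[Section 1.6]{GS1}.

This algebra is graded by $\Z^I/\sum\Z\overline{v_i}$, and each $\vartheta_m$ is homogeneous. Since $M$ contains all $v_i$, the algebra $\mathcal B$ is a sum of graded pieces. So it has the basis $\{\vartheta_p\}_{p\in M}$. The coefficient of $\vartheta_0$ is ${\rm CT}$. Now \eqref{CT} proves Theorem \ref{enum}. \qed

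\section{Proof of Theorem \ref{main} and Corollary \ref{cor}}\label{secproof}

\paragraph{Proof of Theorem \ref{main}.}
By Corollary \ref{leaf}, the variety $U_{G,h}$ is a cluster leaf with $M=\Lambda_G^*$. Theorem \ref{known}(3) for the dual group allows us to apply Theorem \ref{enum}. So the mirror algebra is $\mathcal B$.

By Propositions \ref{lattice} and \ref{dual}, there is an exact sequence
\[
0\longrightarrow K^\vee\longrightarrow N_{G^\vee}\longrightarrow M\longrightarrow0.
\]
By \eqref{ident}, its surjection is $\nu\mapsto-v(\nu)=-\sum\nu_iv_i$. The algebra $\C[K^\vee]$ is $\mathcal O((H^\vee)^n)$. Define the map ${\bf T}\to(H^\vee)^n$ by $X^\kappa\mapsto t^{-\kappa}$. It is injective on characters, so it is flat and surjective. The exact sequence provides an isomorphism
\[
\C[N_{G^\vee}]\otimes_{\C[K^\vee]}\mathcal O({\bf T})\ \stackrel{\sim}{\longrightarrow}\ \mathcal O({\bf T})[M],\qquad X^\nu\longmapsto t^{-\nu}z^{-v(\nu)}.
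\]
It sends $1+X_i$ to $t_i^{-1}z^{-v_i}(1+t_iz^{v_i})$. Moreover $\pr{\nu,v_i^\vee}=\pr{e_i,-v(\nu)}$ and $\pr{e_i,v_i}=0$. So it identifies the $i$-th ring in the formula \eqref{OM} for $\cM_{G^\vee}$ with the $i$-th ring in \eqref{B}, both with scalars extended to $\mathcal O({\bf T})$. A flat base change commutes with finite intersections. Therefore
\[
\mathcal O(\cM_{G^\vee})\otimes_{\C[K^\vee]}\mathcal O({\bf T})\ \cong\ \mathcal B\otimes_{\C[t^{\pm1}]}\mathcal O({\bf T}).
\]
This is the required isomorphism. \qed

\paragraph{Proof of Corollary \ref{cor}.}
Let $U=U_{G,h}$ be smooth, and $Y$ a simple normal crossing compactification. By \cite[Theorem 1.2]{KY}, the mirror algebra of Keel and Yu is an algebra over $\Z[{\rm NE}(Y)]$ with a basis indexed by $M$. The coefficient of $1$ in a product of basis elements is $\sum_\beta\eta_\beta z^\beta$. Here $\eta_\beta$ counts maps $\PP^1\to Y$ of class $\beta$ from a general pointed curve. They pass through a general point, and meet the boundary only at the $x_j$, with the contacts $p_j$.

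These are the maps of Section \ref{secdef}. Indeed, our maps meet the divisor of $p_j$ at a generic point, by Lemma \ref{free}(3). Conversely, the maps of \cite{KY} do so too, since the pull back of the logarithmic tangent bundle is trivial. Hence they have order $p_j$ at $x_j$. For all these maps,
\[
\beta\cdot\overline E_i=d_i+\sum_j{\rm ord}_{p_j}(\overline E_i),
\]
where $\overline E_i\subset Y$ is the closure of $E_i$, and ${\rm ord}_p$ is the valuation defined by $p$.

Make the base change $z^\beta\mapsto\prod t_i^{\beta\cdot\overline E_i}$, and divide the basis element of $p$ by $\prod t_i^{{\rm ord}_p(\overline E_i)}$. We get a mirror algebra in the sense of Definition \ref{defmirror}. Such an algebra is unique, so Theorem \ref{main} applies to it. \qed

\begin{thebibliography}{GHKK}

\bibitem[AB]{AB} H. Arg\"uz, P. Bousseau, \emph{Fock--Goncharov dual cluster varieties and Gross--Siebert mirrors}, J. Reine Angew. Math. 802 (2023).

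\bibitem[BFZ]{BFZ} A. Berenstein, S. Fomin, A. Zelevinsky, \emph{Cluster algebras III: Upper bounds and double Bruhat cells}, Duke Math. J. 126 (2005).

\bibitem[B]{B} P. Bousseau, \emph{Strong positivity for the skein algebras of the 4-punctured sphere and of the 1-punctured torus}, Comm. Math. Phys. 398 (2023).

\bibitem[BC]{BC} P. Bousseau, S. Chattopadhyay, \emph{Intrinsic mirror symmetry for orbifold cubic surfaces and the $A_1$ spherical DAHA}, arXiv:2609.38556.

\bibitem[DP]{DP} R. Donagi, T. Pantev, \emph{Langlands duality for Hitchin systems}, Invent. Math. 189 (2012).

\bibitem[FG]{FG} V. Fock, A. Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES 103 (2006).

\bibitem[GS1]{GS1} A. Goncharov, L. Shen, \emph{Donaldson--Thomas transformations of moduli spaces of G-local systems}, Adv. Math. 327 (2018); arXiv:1602.06479.

\bibitem[GS2]{GS2} A. Goncharov, L. Shen, \emph{Quantum geometry of moduli spaces of local systems and representation theory}, Ast\'erisque, to appear; arXiv:1904.10491.

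\bibitem[GHK]{GHK} M. Gross, P. Hacking, S. Keel, \emph{Birational geometry of cluster algebras}, Algebr. Geom. 2 (2015).

\bibitem[GHKK]{GHKK} M. Gross, P. Hacking, S. Keel, M. Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. 31 (2018).

\bibitem[GHKS]{GHKS} M. Gross, P. Hacking, S. Keel, B. Siebert, \emph{The mirror of the cubic surface}, in: Recent Developments in Algebraic Geometry, Cambridge Univ. Press, 2022.

\bibitem[GPS]{GPS} M. Gross, R. Pandharipande, B. Siebert, \emph{The tropical vertex}, Duke Math. J. 153 (2010).

\bibitem[GSi]{GSi} M. Gross, B. Siebert, \emph{Intrinsic mirror symmetry}, arXiv:1909.07649.

\bibitem[HT]{HT} T. Hausel, M. Thaddeus, \emph{Mirror symmetry, Langlands duality, and the Hitchin system}, Invent. Math. 153 (2003).

\bibitem[J]{J} S. Johnston, \emph{Comparison of non-archimedean and log mirror constructions via the Frobenius structure theorem}, arXiv:2204.00940.

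\bibitem[KY]{KY} S. Keel, T. Y. Yu, \emph{The Frobenius structure theorem for affine log Calabi--Yau varieties containing a torus}, Ann. of Math. 198 (2023).

\bibitem[M1]{M1} T. Mandel, \emph{Scattering diagrams, theta functions, and refined tropical curve counts}, J. London Math. Soc. 104 (2021).

\bibitem[M2]{M2} T. Mandel, \emph{Theta bases and log Gromov--Witten invariants of cluster varieties}, Trans. Amer. Math. Soc. 374 (2021).

\bibitem[Sh]{Sh} L. Shen, \emph{Duals of semisimple Poisson--Lie groups and cluster theory of moduli spaces of G-local systems}, Int. Math. Res. Not. (2022).

\bibitem[ST]{ST} B. Sturmfels, J. Tevelev, \emph{Elimination theory for tropical varieties}, Math. Res. Lett. 15 (2008).

\end{thebibliography}
\end{document}
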